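\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\V}{\mathcal{V}_0}
\newcommand{\E}{\mathsf{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\title[BV regularity in the large for gas dynamics]{BV regularity in the large for entropy solutions of isothermal \& isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\emergencystretch 3em

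\begin{abstract}
We prove that every entropy solution of the $1$-d isothermal or isentropic Euler system, $1\le\gamma\le3$, which is bounded and bounded away from vacuum has locally bounded variation for positive times. The oscillation may be arbitrarily large, and nothing is assumed about the initial data or about how the solution was constructed. The variation obeys a time-averaged Glimm--Lax estimate, and it is locally bounded outside a closed set of dimension less than one. In particular, the Strong Trace property required by the weak-BV theory holds automatically. The proof combines a blow-up analysis with $a$-contraction and front tracking. Its main ingredient is a weighted relative entropy estimate whose constant does not grow with the variation of the comparison function.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction \& main results}
We study the equations of a barotropic gas in one space dimension,
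\begin{equation}\label{euler}
\partial_t\rho+\partial_y(\rho v)=0,\qquad \partial_t(\rho v)+\partial_y(\rho v^2+\rho^\gamma)=0,\qquad 1\le\gamma\le3 .
\end{equation}
The gas is isothermal if $\gamma=1$ and isentropic if $\gamma>1$. Away from vacuum, \eqref{euler} is equivalent \cite{Wagner} to the $p$-system for $u=(\tau,v)$, $\tau=1/\rho$, in the mass coordinate $x$:
\begin{equation}\label{psys}
\partial_t\tau-\partial_xv=0,\qquad \partial_tv+\partial_xp(\tau)=0,\qquad p(\tau)=\tau^{-\gamma}.
\end{equation}
Write \eqref{psys} as $\partial_tu+\partial_xf(u)=0$. An entropy pair is a pair $(\zeta,q_\zeta)$ of $C^2$ functions with $\nabla q_\zeta=\nabla\zeta\nabla f$. The physical pair is
\[
\eta=\tfrac12v^2+e(\tau),\qquad q=p(\tau)v,\qquad e'=-p .
\]
We fix a state space of arbitrary size,
\[
\V=\{(\tau,v):\ \tau_{\min}\le\tau\le\tau_{\max},\ |v|\le v_{\max}\},\qquad \tau_{\min}>0 .
\]

\begin{definition}\label{defsol}
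An entropy solution in an open set $\Omega\subset\R^2$ is a measurable function $u:\Omega\to\V$ such that $\partial_t\zeta(u)+\partial_xq_\zeta(u)\le0$ in distributions for every entropy pair with $\zeta$ convex on $\V$.
\end{definition}

Affine entropies show that $u$ is a weak solution. Let $Q_r(t_0,x_0)$ be the open square with center $(t_0,x_0)$ and side $2r$, and let $Q_r=Q_r(0,0)$.

\begin{theorem}\label{main}
There exist $d\in(0,1)$ and $C>0$, depending only on $\gamma$ and $\V$, such that every entropy solution $u$ in an open set $\Omega$ belongs to $BV_{\loc}(\Omega)$ and has the following properties.
\begin{enumerate}
\item Whenever $Q_{2r}(t_0,x_0)\subset\Omega$,
\begin{equation}\label{mainest}
\frac1r\int_{t_0-r}^{t_0+r}\TV\big(u(t);(x_0-r,x_0+r)\big)^{1/d}\,dt\le C .
\end{equation}
\item There is a relatively closed set $S\subset\Omega$ with $\mathcal H^d(S)=0$ such that each point of $\Omega\setminus S$ lies in an open square on which the total variation of $u(t)$ is bounded uniformly in $t$.
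\end{enumerate}
In particular, if $\Omega=\R^+\times\R$, then for every $T>0$ and every interval $I$,
\begin{equation}\label{GL}
\frac1T\int_T^{2T}\TV(u(t);I)\,dt\le C\Big(1+\frac{|I|}{T}\Big).
\end{equation}
\end{theorem}

The passage to Eulerian coordinates is bilipschitz and preserves time, so the same regularity holds for \eqref{euler}.

Recall that $u$ has the \emph{Strong Trace property} if, for each Lipschitz curve $h$, there are bounded functions $u_\pm(t)$ such that for every $T>0$
\[
\int_0^T\operatorname*{ess\,sup}_{0<s<1/n}|u(t,h(t)\pm s)-u_\pm(t)|\,dt\to0\qquad\text{as }n\to\infty.
\]
Cheng \cite[Theorem 1.1]{Cheng} proved that large BV solutions of the isothermal system are $L^2$-stable among the $\V$-valued weak solutions that dissipate $\eta$ and have this property. For entropy solutions, the trace hypothesis can now be dropped.

\begin{theorem}\label{weakBV}
Every entropy solution in $\R^+\times\R$ has the Strong Trace property. Consequently, let $\gamma=1$, and let $u$ and $u_n$ be entropy solutions that attain data $u^0$ and $u_n^0$ in $L^1_{\loc}$. If $u\in L^\infty(\R^+;BV(\R))$ and $u^0_n-u^0\to0$ in $L^2(\R)$, then $u_n\to u$ in $L^\infty([0,T];L^2([-R,R]))$ for all $T,R>0$.
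\end{theorem}

Three comments delimit these results. First, the lower bound on the density is a hypothesis, as it is in \cite{Cheng}; we do not prove that vacuum cannot form. Second, Theorem \ref{main} allows $u(t)$ to have infinite variation at exceptional times, which locally form a closed set of dimension at most $d$. Third, Definition \ref{defsol} cannot be weakened to the inequality for $\eta$ alone. Indeed, Lorent \& Peng \cite{LP} constructed energy-conserving weak solutions of \eqref{psys} with arbitrarily small oscillation that are not in $BV_{\loc}$ (see also Krupa \cite{Krupa}).

BV solutions of hyperbolic systems were first constructed by Glimm \cite{Glimm}, for data of small variation. Glimm \& Lax \cite{GL} showed that, for genuinely nonlinear $2\times2$ systems, data of small oscillation admit a solution that becomes BV instantly. Large BV data were treated by Nishida \cite{Nishida} for $\gamma=1$, and by Nishida \& Smoller \cite{NS} when $\gamma-1$ is small in terms of the data. For $\gamma>1$ there is no field of decreasing variation of the kind used by Nishida \cite{CJ}. Bressan, Chen \& Zhang \cite{BCZ1,BCZ2} constructed approximate solutions whose variation blows up, even with uniformly positive density. They also showed that the variation stays bounded for solutions with finitely many large shocks \cite{BCZ2}.

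For general bounded data, solutions come from compensated compactness \cite{DiPerna83,LPS,HW}, a method that gives no bound on the variation. Golse \cite{Golse} obtained fractional regularity for such solutions away from vacuum, and Golding \cite{Golding} obtained regularity and trace results for $\gamma=3$. For genuinely nonlinear $2\times2$ systems, Ancona, Marconi \& Talamini \cite{AMT} proved a Liouville theorem, and they describe the expectation that bounded entropy solutions have the fine structure of BV functions. Talamini then proved strong continuity in time \cite{Tal1} and the existence of traces on Lipschitz curves \cite{Tal2}, in a sense weaker than the Strong Trace property. Theorem \ref{main} shows that for gas dynamics these solutions are in fact BV. It applies, for example, to any limit of artificial viscosity approximations with values in $\V$.

Our main tool is the relative entropy method of Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna79}, in the form of $a$-contraction with shifts \cite{LV,KV,GKV}. Chen, Krupa \& Vasseur \cite{CKV} combined it with front tracking to propagate the $L^2$ distance from a rough solution to the set of small BV functions; see \cite{Cheng,CFK} for large isothermal data and for quantitative versions. Bressan, Marconi \& Vaidya \cite{BMV} and Cheng, Faile \& Krupa \cite{ChFK} proved uniqueness theorems for Glimm--Lax solutions by balancing a slowly growing stability constant against a small power of regularity. We use the same balance to prove regularity. Weights on rarefactions also appear in \cite{ChFK}.

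There are three obstacles. The first is that shifts are normally constructed from strong traces; we construct them from blow-ups. The second is that the usual weight grows exponentially with the variation of the comparison function. We replace it by a variable entropy, for which the stability constant is independent of the variation, even though $u$ is close to a constant only in the mean. The third is that estimates on the two sides of a large shock lose a logarithm at the shock. We remove it by a contraction argument across scales.

Section \ref{prelim} fixes notation and states a compactness lemma. Section \ref{strat} states the main proposition and deduces both theorems from it. Section \ref{waves} treats single waves, Section \ref{ft} the front tracking scheme, and Section \ref{weight} the weight. The main proposition is proved in Section \ref{final}. The appendices contain the compactness and blow-up arguments and use only Section \ref{prelim}.

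\section{Preliminaries}\label{prelim}
Constants $C$ depend only on $\gamma$ and $\V$, and on the large shock when one has been fixed. Constants $C_M$ may also depend on a parameter $M$. Auxiliary smooth entropies are considered on a fixed neighborhood of $\V$.

\subsection{The shock \& rarefaction curves}
Let $c=\sqrt{-p'}$ and $H'=-c$. The Riemann invariants $z=v-H(\tau)$ and $w=v+H(\tau)$ travel with speeds $-c$ and $c$. We measure distances between states by the maximum norm in $(w,z)$. The reflection $(x,v)\mapsto(-x,-v)$ exchanges the two families.

The strength of a wave is $\sigma=z_r-z_l$ for a $1$-wave and $\sigma=w_r-w_l$ for a $2$-wave. If $\sigma>0$, the wave is a rarefaction and the other invariant is constant. If $\sigma<0$, it is a shock, and the other invariant decreases by $|\sigma|^3$ times a smooth function. Every entropic jump is such a shock and satisfies the Lax inequalities. A \emph{planar solution} is either a constant in $\V$ or a single shock through the origin with states in $\V$.

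For a function $\psi$ of one variable and an open interval $J$, set
\[
P_1(\psi;J)=(\partial_xz_\psi)^+(J),\qquad P_2(\psi;J)=(\partial_xw_\psi)^+(J),\qquad P=P_1+P_2 .
\]
The total variation is controlled by $P$ and the oscillation.

\subsection{Entropies}
Let $\mu=-\partial_t\eta(u)-\partial_xq(u)\ge0$. Since $C\|\zeta\|_{C^2}\,\eta\pm\zeta$ is convex for every entropy $\zeta$,
\begin{equation}\label{dom}
|\partial_t\zeta(u)+\partial_xq_\zeta(u)|\le C\|\zeta\|_{C^2}\,\mu .
\end{equation}
A cutoff shows that $\mu(Q_r)\le Cr$ if $Q_{2r}\subset\Omega$. The relative pair at a state $V$ is
\begin{align*}
\zeta(u|V)&=\zeta(u)-\zeta(V)-\nabla\zeta(V)\cdot(u-V),\\
q_\zeta(u;V)&=q_\zeta(u)-q_\zeta(V)-\nabla\zeta(V)\cdot(f(u)-f(V)).
\end{align*}
Here $\eta(u|V)$ is comparable to $|u-V|^2$, and $|q(u;V)|\le C\eta(u|V)$. Hence, for a constant $\bar u\in\V$,
\begin{equation}\label{cacc}
\mu(Q_1)+\operatorname*{ess\,sup}_{|t|<1}\int_{-1}^1|u-\bar u|^2\,dx\le C\iint_{Q_2}|u-\bar u|^2 .
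\end{equation}

We use the construction of Perthame \& Tzavaras \cite{PT}. The entropy equations read $\partial_wq_\zeta=c\,\partial_w\zeta$ and $\partial_zq_\zeta=-c\,\partial_z\zeta$. Modify $c$ away from a neighborhood of $[\tau_{\min},\tau_{\max}]$ so that the coefficients are smooth in the whole $(w,z)$-plane. Solve the Goursat problem with data $c^{-1/2}$ on $\{w=\xi\}\cup\{z=0\}$. This gives entropy pairs $\E_\xi=(\Theta_\xi,\Xi_\xi)$, smooth in $(\xi,u)$, with
\[
\Theta_\xi=c^{-1/2},\qquad \Xi_\xi=c\,\Theta_\xi\qquad\text{on }\{w=\xi\}.
\]
Differentiation shows that, for any $G\in C^2$ and any $\xi_0$,
\begin{equation}\label{kin}
\int_{\xi_0}^{w}G'(\xi)\,\E_\xi(u)\,d\xi
\end{equation}
is an entropy pair. We call it a pair of type $w$. Pairs of type $z$ are defined in the same way, with $\Xi_\xi=-c\,\Theta_\xi$ on $\{z=\xi\}$.

\subsection{Frames}
For $b\ge0$, the relation $dy=(\tau+b)\,dx+v\,dt$ defines bilipschitz coordinates $(t,y)$ on each square. We call them a \emph{frame}, and we count the Lagrangian coordinates as a frame too. Put $\rho=1/(\tau+b)$. In the frame, a pair $(\zeta,q_\zeta)$ becomes $(\rho\zeta,\,q_\zeta+\rho v\zeta)$, and its divergence is pushed forward \cite{Wagner}. The characteristic speeds become
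\[
\lambda_{1,2}=v\mp(\tau+b)c .
\]
In a state $u$, a ray of speed $\lambda$ in the frame has Lagrangian speed $s=(\lambda-v)/(\tau+b)$. The flux of the pair through this ray is $q_\zeta-s\zeta$. If solutions converge in $L^1_{\loc}$, their changes of coordinates converge locally uniformly. So planar solutions and blow-ups correspond from one frame to another.

Two choices of $b$ will be used. For $b=1$, the function $(\tau+b)c$ has negative derivative, which gives
\begin{equation}\label{diag}
\partial_w\lambda_2>|\partial_z\lambda_2|,\qquad \partial_z\lambda_1>|\partial_w\lambda_1|\qquad\text{on }\V .
\end{equation}
The frame \emph{adapted} to a state $\bar u$ has $b=\frac{3-\gamma}{\gamma+1}\bar\tau\ge0$. In this frame,
\begin{equation}\label{adapted}
d\lambda_1=dz,\qquad d\lambda_2=dw\qquad\text{at }\bar u .
\end{equation}

\subsection{Compactness}
\begin{lemma}\label{frac}
There exists $m>2$ such that, for every entropy solution in $Q_2$ and every $0<h<1$,
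\[
\int_{-1}^1\iint_{\substack{|x|,|x'|<1\\|x-x'|<h}}|u(t,x)-u(t,x')|^m\,dx\,dx'\,dt\le Ch^2\big(\mu(Q_2)+h^{m-1}\big).
\]
Consequently, the entropy solutions in a given open set form a compact subset of $L^2_{\loc}$, and an entropy solution in $\R^2$ with $\mu=0$ is constant.
\end{lemma}

The two consequences are known \cite{DiPerna83b,AMT}, but we need the estimate itself. It is proved in Appendix \ref{appA}.

\section{Blow-ups and the main proposition}\label{strat}
A \emph{blow-up} of $u$ at a point $X$ is an $L^2_{\loc}$ limit of $u_{X,r}=u(X+r\,\cdot)$ along a sequence $r\to0$.

\begin{proposition}\label{planar}
An entropy solution has at least one planar blow-up at $\mathcal H^1$-almost every point. Moreover, it is continuous in time with values in $L^2_{\loc}$.
\end{proposition}

This is proved in Appendix \ref{appB}. From now on we use the continuous representative. The main proposition is an $\eps$-regularity statement near every planar solution.

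\begin{proposition}\label{mainprop}
For every planar solution $\bar u$ there exist $R,\theta,\bar C>0$ such that the following holds. If $u$ is an entropy solution in $Q_R$ and $\iint_{Q_R}|u-\bar u|^2<\theta$, then
\[
\TV(u(t);(-1,1))\le\bar C\qquad\text{for all }|t|<1 .
\]
\end{proposition}

The covering argument below is of a type that goes back to Almgren's work on minimal surfaces.

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be an entropy solution in $Q_2$. By Proposition \ref{mainprop}, each point of $\overline Q_1$ with a planar blow-up is the center of a \emph{regular} square. This means an open square on which the variation of the time slices is bounded, uniformly over all solutions in an $L^2_{\loc}$ neighborhood of $u$.

The part of $\overline Q_1$ not covered by regular squares is compact, and it is $\mathcal H^1$-null by Proposition \ref{planar}. Cover it by finitely many \emph{exceptional} squares $Q_{r_i}(X_i)$, with $X_i\in\overline Q_1$ and $\sum r_i\le\frac14$. Finitely many regular squares cover the rest of $\overline Q_1$. The resulting cover serves all solutions near $u$. By Lemma \ref{frac}, finitely many covers serve all solutions in $Q_2$. The number of regular squares and the bounds on them are therefore uniform. Also, there is $d<1$ such that $\sum r_i^d\le\frac12$ for each of these covers.

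Since $Q_{2r_i}(X_i)\subset Q_2$, we can rescale and repeat the construction in each exceptional square. Regard $Q_1$ as generation $0$. The exceptional squares of generation $n$ satisfy $\sum r^d\le2^{-n}$. Thus almost every time slice misses all squares of some generation. Such a slice is covered by the regular squares attached to the exceptional squares that it meets. Hence
\[
\TV(u(t);(-1,1))\le C\sum_j\ind_{\{|t-t_j|<r_j\}}\qquad\text{for a.e. }t\in(-1,1),
\]
where the sum runs over the exceptional squares $Q_{r_j}(t_j,x_j)$ of all generations. The $L^{1/d}$ norm of the right side is at most $C\sum r_j^d\le C$. By scaling, this is \eqref{mainest}. It shows that $\partial_xu$ is a measure, and so is $\partial_tu=-\partial_xf(u)$.

Let $S$ be the set of points that lie in no open square with uniformly bounded variation. It is closed, and $S\cap Q_1$ is covered by the exceptional squares of each generation. So $\mathcal H^d(S)=0$. Finally, \eqref{GL} follows by covering $[T,2T]\times I$ with squares of radius $T/4$.
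\end{proof}

\begin{proof}[Proof of Theorem \ref{weakBV}]
For almost every $t$, the function $u(t)$ is in $BV_{\loc}$ and has one-sided limits everywhere. Dominated convergence gives the Strong Trace property. The second assertion then follows from \cite[Theorem 1.1]{Cheng}.
\end{proof}

\section{Relative entropy and shifts for single waves}\label{waves}

\subsection{Shifts without strong traces}
Fix a frame. A \emph{couple} consists of two convex entropy pairs $\E_l,\E_r$, written in this frame. For a Lipschitz curve $h$, put
\[
D_h=\dive_{t,y}\big(\E_l(u)\ind_{\{y<h(t)\}}+\E_r(u)\ind_{\{y>h(t)\}}\big).
\]
By the theory of weak normal traces \cite{CF}, $D_h$ is a measure. It is nonpositive off the curve. On the curve it equals $g(t)\,dt$, where $g$ is bounded and depends linearly on the couple. If $u$ is planar and $h$ is a ray, then $g$ is the flux of $\E_r$ on the right of the ray minus the flux of $\E_l$ on its left.

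\begin{lemma}\label{shift}
Let $\mathcal F$ be a uniformly bounded family of couples. Suppose that for each planar solution there is a forward ray from the origin, with speed in $[\lambda',\lambda'']$, on which $g\le0$ for all couples in $\mathcal F$. Then, for every entropy solution and every starting point, there is a Lipschitz curve $h$ with $\lambda'\le\dot h\le\lambda''$ such that $D_h\le0$ for all couples in $\mathcal F$.
\end{lemma}

The curve is defined on any time interval for which these speeds keep it in a compact subset of the domain.

\begin{proof}
Fix $\eps>0$ and $\lambda>|\lambda'|+|\lambda''|$. By Proposition \ref{planar}, there is an open set $O$ of times, with $|O|<\eps$, such that every point $(t,y)$ with $t\notin O$ has a planar blow-up. To a straight step of duration $r$ from $(t,y)$, associate the box $B=(t,t+r)\times(y-\lambda r,y+\lambda r)$. We always have $|D_h|(B)\le Cr$, where now $C$ depends on $\mathcal F$ and $\lambda$.

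If $t\in O$, take any admissible step with $r<\eps$ and $[t,t+r]\subset O$. If $t\notin O$, follow the ray given by a planar blow-up. We claim that $r<\eps$ can be chosen so that $D_h(B)\le C\eps r$ for all couples. To see this, rescale to $r=1$. Take a test function $0\le\varphi\le1$ in $B$ that equals $1$ on the ray except during a time $\eps$. Then $D_h(B)\le\langle D_h,\varphi\rangle+C\eps$. Along the blow-up sequence, $\langle D_h,\varphi\rangle$ converges to a nonpositive number, uniformly on $\mathcal F$. This proves the claim.

Continue by transfinite induction, extending the curve by continuity at limit times. Countably many steps exhaust the time interval and produce a curve $h_\eps$. For a test function $\varphi\ge0$, replace $\varphi$ in each box by its value at the starting point of the step. This gives
\[
\langle D_{h_\eps},\varphi\rangle\le C\|\varphi\|_{C^1}\Big(\eps\sum r_j+|O|+\sum r_j^2\Big)\to0\qquad\text{as }\eps\to0.
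\]
Any uniform limit $h$ of the curves $h_\eps$ satisfies $D_h\le0$.
\end{proof}

\begin{remark}\label{variable}
If $\mathcal F$ lies in a finite-dimensional space, then for almost every $t$ the inequality $g(t)\le0$ holds for all couples at once. By the product rule, the contribution of the curve therefore stays nonpositive when the coefficients of the pairs are Lipschitz functions on each side, provided that their values on the curve give couples in $\mathcal F$.
\end{remark}

\subsection{Small shocks}
We treat $2$-waves; the statements for $1$-waves follow by reflection. For a Lagrangian speed $s$, set
\begin{gather*}
\Psi_\zeta(u,s;V)=q_\zeta(u;V)-s\,\zeta(u|V),\qquad A=v-v_V-c_V(\tau-\tau_V),\\
\mathcal R(u,s;V)=p(\tau|\tau_V)+(c_V-s)A,
\end{gather*}
where $p(\tau|\tau_V)=p(\tau)-p(\tau_V)-p'(\tau_V)(\tau-\tau_V)$. Since $q(u;V)=(p-p_V)(v-v_V)$, differentiation in the $w$-coordinate of $V$ gives
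\begin{equation}\label{dPsi}
\partial_{w_V}\Psi_\eta=-\tfrac12\mathcal R .
\end{equation}
For a general entropy $\zeta$, the right side is multiplied by $(\zeta_{vv}-\zeta_{\tau v}/c)(V)$.

Fix $\bar u\in\V$ and write $\Delta=(\Delta w,\Delta z)=(w-\bar w,z-\bar z)$. Set
\[
k=\frac{\gamma+1}{4\bar\tau},\qquad a_*=\frac{k}{4\bar c},\qquad \zeta^\perp=\partial_z^2\zeta(\,\cdot\,|\bar u)(\bar u).
\]
For example, $\eta^\perp=\frac12$. With $V=\bar u$ we have
\begin{equation}\label{taylor}
\begin{gathered}
c-\bar c=k(\Delta w-\Delta z)+O(|\Delta|^2),\qquad A=\Delta w+O(|\Delta|^2),\\
p(\tau|\bar\tau)=\tfrac k2(\Delta w-\Delta z)^2+O(|\Delta|^3),\\
\Psi_\zeta(u,s;\bar u)=-\bar c\,\zeta^\perp\Delta z^2+O(|\Delta|^3+|s-\bar c||\Delta|^2).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{Rchar}
\tfrac12\mathcal R(u,c(\tau);\bar u)=\tfrac k4(\Delta z^2-\Delta w^2)+O(|\Delta|^3).
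\end{equation}

The next lemma is a variant of the small-shock estimate of \cite{GKV} in which the entropy itself may change across the shock.

\begin{lemma}\label{small}
Fix a frame, numbers $\lambda_1(\bar u)<\lambda_*<\lambda_2(\bar u)$ and $\hat\lambda>\max_{\V}\lambda_2$, and a finite-dimensional normed space $\mathcal X$ of smooth entropies that contains $\eta$. Let $\zeta\in\mathcal X$ satisfy $\zeta^\perp>a_*$. Suppose that, for each $u\in\V\setminus\{\bar u\}$,
\begin{equation}\label{F}
F(u,s):=\tfrac12\mathcal R(u,s;\bar u)+\Psi_\zeta(u,s;\bar u)<0
\end{equation}
on some ray with speed in $(\lambda_*,\hat\lambda)$.

Then there is $\kappa_0>0$ such that Lemma \ref{shift} applies, with speeds in $[\lambda_*,\hat\lambda]$, to the family of all couples of relative pairs $\eta_l(\cdot|V_l)$, $\eta_r(\cdot|V_r)$ of the following kind. The states $V_l,V_r$ are within $\kappa_0$ of $\bar u$ and form a $2$-shock of strength $-\alpha$, and $\eta_l,\eta_r\in\mathcal X$ satisfy
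\[
\|\eta_l-\eta\|\le\kappa_0,\qquad \|\eta_r-\eta_l-\alpha\zeta\|\le\kappa_0\alpha .
\]
\end{lemma}

\begin{proof}
\emph{States near $\bar u$.} Let the planar solution be a $2$-shock $(u_-,u_+)$ near $\bar u$, with strength $-\beta\le0$ and Lagrangian speed $s$. Constants are included as the case $\beta=0$, $s=c(\tau)$. Take the ray along the shock. Then
\begin{align*}
g&=\Psi_{\eta_r}(u_+,s;V_r)-\Psi_{\eta_l}(u_-,s;V_l)\\
&=\Pi+\big[\Psi_{\eta_l}(u_-,s;V_r)-\Psi_{\eta_l}(u_-,s;V_l)\big]+\Psi_{\eta_r-\eta_l}(u_+,s;V_r),
\end{align*}
where $\Pi$ is the production of $\eta_l$ at the shock $(u_-,u_+)$. Put
\[
d_1=\tfrac12(w_-+w_+-w_l-w_r),\qquad d_2=z_--z_l,\qquad d_3=\beta-\alpha .
\]
The quantity $g$ is a smooth function of $V_l$, $\alpha$, the $d_i$, $\eta_l$ and $(\eta_r-\eta_l)/\alpha$. By the first formula, it vanishes to second order at $d_1=d_2=d_3=0$. At $\alpha=0$ it equals $\Pi$, which is divisible by $d_3^3$. Therefore
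\[
g=\pi\,d_3^3+\alpha\,\mathcal Q(d_1,d_2,d_3),
\]
where $\pi$ and the coefficients of the quadratic form $\mathcal Q$ are continuous functions of all the variables.

We find their values at the base point from the cubic Taylor polynomial of $g$, with $\eta_l=\eta$ and $\eta_r=\eta+\alpha\zeta$. To third order, $\Pi=-\bar c\,p''|\tau_+-\tau_-|^3/12=-k\beta^3/24$, and the last term of $g$ is $-\alpha\bar c\zeta^\perp d_2^2$. For the bracket, use \eqref{dPsi} along the segment from $V_l$ to $V_r$; the change of $z$ contributes only at fourth order. With $\xi=w_V-\frac12(w_-+w_+)$, we have $c_V-s=k(\xi+d_2)$ and $A=\frac\beta2-\xi$ to first order. Thus $\mathcal R=\frac k2(\frac{\beta^2}4-\xi^2+d_2^2)$ to second order. Integrating $\frac12\mathcal R$ over $|\xi+d_1|\le\frac\alpha2$ and adding the three terms gives, at the base point,
\[
\pi=-\frac k{24},\qquad \mathcal Q=-\frac k4d_1^2-\bar c(\zeta^\perp-a_*)d_2^2-\frac k{16}d_3^2 .
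\]
Since $d_3\ge-\alpha$ and $\frac1{24}<\frac1{16}$, there is $\delta_0>0$ such that $g\le0$ whenever $|u_\pm-\bar u|\le2\delta_0$ and $\kappa_0$ is small. We also take $\delta_0$ so small that $\lambda_1<\lambda_*<\lambda_2$ on this neighborhood.

\emph{Other constants.} For a constant $u$ we have $g=\alpha(F(u,s)+O(\kappa_0))$. On the compact set $\{|u-\bar u|\ge\delta_0\}$, the rays in \eqref{F} can be chosen with a uniform negative margin. The margin persists if the state and the speed are changed by at most some $\beta_0\in(0,\delta_0)$.

\emph{Other shocks $(u_-,u_+)$.} If the shock speed is at most $\lambda_*$, use the ray already chosen for the constant $u_+$. Suppose that the speed exceeds $\lambda_*$. If $|u_+-u_-|\ge\beta_0$, follow the shock; then $g\le-\beta_0^3/C+O(\kappa_0)<0$. If $|u_+-u_-|<\beta_0$ and $|u_+-\bar u|<\delta_0$, we are in the first case. In the remaining case, use the ray chosen for $u_+$, moved slightly if it coincides with the shock. It lies in one of the two states, and the margin gives $g<0$.

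In all cases the ray is independent of the couple.
\end{proof}

\begin{lemma}\label{crude}
In Lagrangian coordinates, with $\lambda_*=\frac12\min_{\V}c$, the entropy $\zeta=\Lambda\eta$ satisfies the hypotheses of Lemma \ref{small} if $\Lambda$ and $\hat\lambda$ are large.
\end{lemma}

\begin{proof}
We have $\partial_sF=-\frac12A-\Lambda\eta(u|\bar u)$ and $|F(u,\bar c)|\le C\Lambda\eta(u|\bar u)$. If $\frac12A+\frac9{10}\Lambda\eta(u|\bar u)\ge0$, a fixed large $s$ gives \eqref{F}. Otherwise $|\Delta|\le C/\Lambda$. Since $\eta(u|\bar u)=\frac14(\Delta w^2+\Delta z^2)+O(|\Delta|^3)$, we then have $\Lambda|\Delta|\le\frac52$ for large $\Lambda$.

In this case take $s=c(\tau)$. On $\{z=\bar z\}$, integration of $\partial_w\Psi_\eta=(c-s)\partial_w\eta(u|\bar u)$ gives $\Psi_\eta=-\frac k{12}\Delta w^3+O(\Delta w^4)$. Together with \eqref{taylor} and \eqref{Rchar}, this yields
\[
F=-\tfrac k4\Delta w^2-\tfrac{k\Lambda}{12}\Delta w^3+\big(\tfrac k4-\tfrac{\Lambda\bar c}2\big)\Delta z^2+O(|\Delta z||\Delta|+|\Delta|^3),
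\]
uniformly in $\Lambda$. The second term is at most $\frac{5k}{24}\Delta w^2$, so $F<0$ for large $\Lambda$.
\end{proof}

\subsection{Rarefactions}
Let $(V_l,V_r)$ be a $2$-rarefaction of strength $\sigma$, placed on a straight line of speed $\lambda_2(V_r)$ in the frame. Suppose that $\eta_l$ is close to $\eta$ and that $\eta_r=\eta_l+\sigma\zeta$ is convex. Approximate the indicator functions in $D_h$ by monotone smooth functions of $y-\lambda_2(V_r)t$. With \eqref{dPsi} we obtain, for every entropy solution,
\begin{equation}\label{rar}
g\le\sigma\sup_{u\in\V}\Big[-\tfrac\omega2\,\mathcal R(u,s;V_r)+\Psi_\zeta(u,s;V_r)\Big]+C\sigma^2 .
\end{equation}
Here $s$ is the Lagrangian speed of the line in the state $u$, and the number $\omega$ tends to $1$ as $\eta_l\to\eta$. In Lagrangian coordinates, $\mathcal R=p(\tau|\tau_r)\ge0$, so $g\le C\sigma^2$ when $\zeta=0$.

\subsection{A large shock}
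We need the estimate of \cite{LV,KV} with a quadratic margin.

\begin{lemma}\label{large}
Let $(\bar u_l,\bar u_r)$ be a $1$-shock with states in $\V$. There exist $a_0\in(0,1)$, $\lambda_*<0$ and $\hat\lambda$ with the following property. For each planar solution there is a ray of Lagrangian speed $s\in[-\hat\lambda,\lambda_*]$ whose adjacent states $u_\pm$ satisfy
\[
a_0\Psi_\eta(u_+,s;V_r)-\Psi_\eta(u_-,s;V_l)\le-C^{-1}\big(|u_--V_l|^2+|u_+-V_r|^2\big)
\]
for all $1$-shocks $(V_l,V_r)$ close to $(\bar u_l,\bar u_r)$.
\end{lemma}

\begin{proof}
Parametrize the $1$-shock curve from $V_l$ as $U(\xi)$, where $\xi=\tau_l/\tau-1\ge0$. Let $s(\xi)$ be the speed, and let $V_r=U(\xi_0)$. Differentiating the Rankine--Hugoniot relation gives DiPerna's identity \cite{DiPerna79},
\begin{equation}\label{diperna}
\Psi_\eta(U(\xi),s(\xi);V_r)=\int_{\xi_0}^\xi s'(\xi')\big[\eta(V_l|U(\xi'))-\eta(V_l|V_r)\big]\,d\xi'.
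\end{equation}
Here $s'<0$, and $\eta(V_l|U(\xi))$ has positive derivative for $\xi>0$. So \eqref{diperna} is at most $-C^{-1}|U(\xi)-V_r|^2$ for bounded $\xi$.

By the case $\xi=0$, we can choose $\lambda_*<-c(\bar\tau_l)$ with $\Psi_\eta(\bar u_l,\lambda_*;\bar u_r)<0$. On a small ball $B$ around $\bar u_l$ we then have
\[
\Psi_\eta(u,\lambda_*;V_r)\le-C^{-1},\qquad \Psi_\eta(u,s;V_l)\ge C^{-1}|u-V_l|^2\quad\text{for }s\le\lambda_* .
\]
Let $u_-$ be the left state of the planar solution. If $u_-\notin B$, use a large negative speed $-\hat\lambda$. Then $\Psi_\eta(u_-,-\hat\lambda;V_l)\ge C^{-1}$, and a small $a_0$ suffices. If $u_-\in B$ and there is no shock of speed at most $\lambda_*$, use the speed $\lambda_*$.

In the remaining case, follow the shock. Its right state and speed differ by $O(|u_--V_l|)$ from $U(\xi)$ and $s(\xi)$, where $\xi=\tau_-/\tau_+-1$. Since $\Psi_\eta(\cdot,s;V_r)$ vanishes to second order at $V_r$, \eqref{diperna} gives
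\[
\Psi_\eta(u_+,s;V_r)\le-C^{-1}|u_+-V_r|^2+C|u_--V_l|^2 .
\]
Again a small $a_0$ suffices.
\end{proof}

\section{Modified front tracking scheme}\label{ft}
We use the scheme of \cite{CKV}, with data of small amplitude but possibly large variation. The background $\bar u$ is a constant or a $1$-shock, and a frame is fixed.

\subsection{Construction of the wave pattern}
Take piecewise constant data close to $\bar u(0,\cdot)$, and a parameter $\nu>0$. Solve the Riemann problems and split each rarefaction into fronts of strength at most $\nu$. A rarefaction front moves with speed $\lambda_1(V_l)$ or $\lambda_2(V_r)$, according to its family. A shock moves along a curve given by Lemma \ref{shift}. In our applications, the speeds of all $1$-fronts are separated from those of all $2$-fronts by a fixed gap.

When two fronts meet, solve the new Riemann problem. An outgoing rarefaction that continues an incoming rarefaction front of the same family remains a single front. All other outgoing rarefactions are \emph{new} and are split. A rarefaction front is \emph{original} if it continues a front present at time $0$.

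If several pairs of adjacent fronts meet at the same time, keep one pair together and slightly widen all other gaps. At the $j$-th such time, move each front by at most $2^{-j}\nu$. The curves are then restarted from the new positions. We denote the resulting function by $\psi$.

If $\bar u$ is a shock, there is one \emph{large} front, and the others are \emph{small}. The small fronts on its left and the $1$-fronts on its right are called \emph{incoming}. The $2$-fronts on its right are called \emph{outgoing}. When an incoming front of strength $\sigma$ hits the large front, the result is a large front and a $2$-wave of size at most $C|\sigma|$, because the Riemann solver is locally Lipschitz. We call this wave \emph{reflected} and always regard it as new.

\subsection{Interaction estimates}
At an interaction of two small fronts $\sigma',\sigma''$, compare in each family the outgoing strength with the sum of the incoming strengths. The sum of the two absolute differences is the amount \emph{generated}. The cubic form of the jump in the other Riemann invariant shows that this amount is at most
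\begin{equation}\label{inter}
\begin{cases}
C|\sigma'\sigma''|(|\sigma'|+|\sigma''|)&\text{for fronts of the same family},\\
C|\sigma'\sigma''|(|\sigma'|^2+|\sigma''|^2)&\text{for fronts of different families}.
\end{cases}
\end{equation}
Let $\G$ be the total amount generated.

\begin{lemma}\label{wellposed}
Suppose that the initial states are within $M\kappa$ of the corresponding states of $\bar u$, and that the small fronts initially have total size at most $M$. If $\bar u$ is a shock, suppose that the incoming fronts initially have total size $W^{\rm in}\le M\kappa$.

If $\kappa$ is small in terms of $M$, then there are finitely many interactions in bounded time. The states stay within $C_M\kappa$ of those of $\bar u$, the small fronts have total size at most $M+1$, and each rarefaction front has strength at most $C_M\nu$. Moreover,
\[
\G\le C_M\kappa^2,
\]
and the reflected waves have total size at most $C(W^{\rm in}+\G)$.
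\end{lemma}

\begin{proof}
Argue by induction on the interactions, assuming that $\G\le\kappa$ so far. The total size of the incoming fronts grows only by generation. This gives the bound on the reflected waves, and then the bound on the total size.

Consider the partial sums of the signed strengths in one family. Take them from the left, except to the right of the large front, where they are taken from the right. Initially they are at most $C_M\kappa$ in modulus. At an interaction, their maximum modulus grows by at most the generated or reflected amount. So they remain at most $C_M\kappa$, and so does each single strength. The partial sums differ from the increments of $w$ and $z$ by at most $C\sum|\sigma|^3$. This gives the bound on the states.

Next consider the sum of $|\sigma'\sigma''|$ over all pairs of small fronts in which a $2$-front is to the left of a $1$-front. It loses the corresponding term at each crossing, and its total increase is at most $C_M$. Hence $\sum|\sigma'\sigma''|\le C_M$ over all crossings.

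For interactions in the same family with opposite signs, $|\sigma'\sigma''|\le C_M\kappa\min(|\sigma'|,|\sigma''|)$, and these minima add up to at most $M+1$. When two shocks merge, $\sum\sigma^2$ increases by $2\sigma'\sigma''$, up to the effect of generation. This quantity is at most $C_M\kappa$, and its total decrease through cancellation, generation and absorption is also at most $C_M\kappa$. Hence $\sum|\sigma'\sigma''|\le C_M\kappa$ over all interactions in the same family. Now \eqref{inter} gives $\G\le C_M\kappa^2$, which closes the induction.

By \eqref{inter}, a rarefaction front grows only when it crosses a front $\sigma'$ of the other family, and then by a factor at most $1+C|\sigma'|$. The total size that it crosses is at most $M+1$. This gives the bound $C_M\nu$.

It remains to count interactions. Each splitting after time $0$ uses at least $\nu$ of the generated or reflected amount, so there are finitely many splittings. Suppose that interactions accumulate at a finite time. Eventually the number of fronts is constant, and each interaction produces a $1$-front followed by a $2$-front. Label the fronts by their order. Take a maximal block of consecutive labels in which every adjacent pair interacts infinitely often. All positions in the block have the same limit. But its first member is eventually a $1$-front and its last member a $2$-front, so their distance grows at a fixed positive rate. This is a contradiction.
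\end{proof}

We will use the following consequence of the definitions.
\begin{equation}\label{book}
\parbox{0.85\textwidth}{The total strength of any set of rarefaction fronts is at most the initial strength of the original fronts in the set, plus $\G$. For outgoing fronts, the total reflected size must be added.}
\end{equation}

For BV data, we sample on a fine grid and run the scheme. We then let $\nu\to0$, and afterwards let the mesh tend to $0$. The initial strengths at the small jumps differ from the jumps of $w$ and $z$ by at most $C_M\kappa^2$ in total. By Helly's theorem and lower semicontinuity, the estimates below pass to the limit at the final time. We omit the terms that vanish with the mesh.

\section{Construction of the weight}\label{weight}
In this section $\bar u$ is a constant. The essential point of the following proposition is that $C_0$ does not depend on $M$.

\begin{proposition}\label{step}
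There exist $C_0,L,R_0$, depending only on $\gamma$ and $\V$, with the following property. Let $M\ge1$, let $\kappa$ be small in terms of $M$, and let $\theta$ be small in terms of $M$ and $\kappa$. Let $u$ be an entropy solution with $\iint_{Q_{R_0}}|u-\bar u|^2\le\theta$ for some $\bar u\in\V$. Let $\psi_0$ be a function on $(-L,L)$ with
\[
|\psi_0-\bar u|\le\kappa,\qquad P(\psi_0;J)\le M|J|+\kappa\quad\text{for all }J .
\]
Then there is a function $\psi_1$ on $(-1,1)$ with $|\psi_1-\bar u|\le C_M\kappa$ such that, for all $J\subset(-1,1)$,
\begin{align}
\int_{-1}^1|u(1)-\psi_1|^2&\le C_0\int_{-L}^L|u(0)-\psi_0|^2,\label{stab}\\
P(\psi_1;J)&\le C_0|J|+C_M\kappa^2,\label{olei}\\
P_i(\psi_1;J)&\le P_i(\psi_0;J_i)+C_M\kappa^2.\label{transp}
\end{align}
Here $J_1$ and $J_2$ are the $\sqrt\kappa$-neighborhoods of $J+\bar c$ and $J-\bar c$.
\end{proposition}

We work in the frame adapted to $\bar u$, where $k=1/(\bar\tau+b)$. The entropies constructed below depend continuously on $\bar u$. All thresholds come from Taylor expansions and from strict inequalities on compact sets, so they can be chosen independently of $\bar u\in\V$.

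\subsection{Two auxiliary entropies}
\begin{lemma}\label{aux}
For each $\eps\in(0,\frac12)$ there exist $\delta>0$ and smooth entropies $\zeta_2,\zeta_0$ such that:
\begin{enumerate}
\item $\|\zeta_2\|_{C^2}\le C$ and $\zeta_0\ge0$, and $\zeta_0$ and its flux vanish where $|u-\bar u|\le\delta$;
\item on a line of speed $\lambda_2(\bar u)$, the function $\frac12\mathcal R(u,s;\bar u)+(1-\eps)a_*\Psi_{\zeta_2}(u,s;\bar u)$ is bounded below by a positive multiple of $|u-\bar u|^2$;
\item $\zeta=(1+\eps)a_*\zeta_2+\zeta_0$ satisfies the hypotheses of Lemma \ref{small}, with $\lambda_*=\frac12(\bar v+\lambda_2(\bar u))$ and with $\hat\lambda$ independent of $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the line in (2) we have $\bar c-s=(v-\bar v+\bar c(\tau-\bar\tau))/(\tau+b)$. Thus
\[
(\tau+b)\mathcal R=(v-\bar v)^2+\big[(\tau+b)p(\tau|\bar\tau)-\bar c^2(\tau-\bar\tau)^2\big].
\]
The bracket vanishes to second order at $\bar\tau$. Its second derivative is
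\[
(\tau+b)p''+2p'=\gamma\tau^{-\gamma-2}\big((\gamma-1)\tau+(3-\gamma)\bar\tau\big)>0 .
\]
Therefore
\[
\mathcal R\ge C^{-1}|\Delta|^2,\qquad \tfrac12\mathcal R=\tfrac k4(\Delta w^2+\Delta z^2)+O(|\Delta|^3).
\]

Let $\zeta_2$ be $\bar c^{1/2}$ times the entropy of type $z$ with $\xi_0=\bar z$ and $G'(\bar z+\xi)=\xi\chi(\xi/\delta_1)$. Here $0\le\chi\le1$ is a smooth cutoff, supported in $[-1,1]$ and equal to $1$ near $0$. Then $\|\zeta_2\|_{C^2}\le C$ and $\zeta_2^\perp=1$. On the line in (2),
\[
a_*|\Psi_{\zeta_2}|\le\tfrac k4(1+C|\Delta|)\min(\Delta z^2,\delta_1^2).
\]
This proves (2) for $|\Delta|\le\eps/C$, for any $\delta_1$. It proves (2) for the other states once $\delta_1$ is small.

Let $F_0$ be the function \eqref{F} for the entropy $(1+\eps)a_*\zeta_2$. By \eqref{taylor} and \eqref{Rchar},
\[
F_0(u,c(\tau))=-\tfrac k4(\Delta w^2+\eps\Delta z^2)+O(|\Delta|^3).
\]
Choose $\delta$ so small that this is negative, and $\lambda_2(u)>\lambda_*$, for $0<|\Delta|\le2\delta$. Then choose $\eps'\in(0,1)$ so that $F_0(u,c(\tau)+\eps')<0$ for $\delta\le|\Delta|\le2\delta$.

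Let $\chi_0$ be smooth and nondecreasing, zero on $[0,\delta]$ and positive beyond $\delta$. Take the pair of type $w$ with $\xi_0=\bar w$, $G(\bar w)=0$ and
\[
G'(\bar w+\xi)=\operatorname{sgn}(\xi)\chi_0(|\xi|)e^{n|\xi|}.
\]
Since $0\le G\le|G'|/n$, this pair equals $G(w)\big(c^{-1/2}(1,c)+O(1/n)\big)$. Add the corresponding pair of type $z$. For large $n$, the sum $(\tilde\zeta,\tilde q)$ vanishes for $|\Delta|\le\delta$. Elsewhere it satisfies $\tilde\zeta>0$ and $|\tilde q|\le(c+\eps'/2)\tilde\zeta$.

Set $\zeta_0=\Lambda\tilde\zeta$. To verify \eqref{F}, take $s=c(\tau)$ if $|\Delta|\le\delta$, and $s=c(\tau)+\eps'$ if $\delta<|\Delta|\le2\delta$. If $|\Delta|>2\delta$, take a fixed speed in the frame so large that $s\ge c(\tau)+1$ for all states. Then $\Psi_{\zeta_0}\le-\Lambda\tilde\zeta/2$, which dominates $F_0$ when $\Lambda$ is large.
\end{proof}

Reflection gives an entropy $\zeta_1$ that plays the role of $\zeta_2$ for $1$-waves, with the same $\zeta_0$.

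\subsection{Proof of Proposition \ref{step}}
We will choose $\eps$ in terms of $M$, then a length $\ell$, then $\kappa$, and finally $\theta$. Extend $\psi_0$ by constants and run the scheme in the adapted frame. The shifts come from Lemmas \ref{small} and \ref{aux}, with $\mathcal X$ spanned by $\eta,\zeta_0,\zeta_1,\zeta_2$. Lemma \ref{wellposed} applies with $CM$ in place of $M$. The function $\psi_1$ will be the limit of $\psi(1)$, written in the variable $x$.

\emph{Step 1: transport of rarefactions.} Every rarefaction front has speed within $C_M\kappa$ of $\lambda_i(\bar u)$. As $\theta\to0$, the change of coordinates converges uniformly to $y=(\bar\tau+b)x+\bar vt$. So \eqref{book} gives \eqref{transp}. It also bounds the rarefactions in any interval at any time. The shocks are then controlled by the bound on partial sums. We obtain
\begin{equation}\label{localTV}
\sum_{y_j(t)\in J}|\sigma_j|\le CM|J|+C_M\kappa ,
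\end{equation}
where $y_j$ and $\sigma_j$ are the positions and strengths of the fronts.

\emph{Step 2: decay of rarefactions.} Fix an interval $J$ in the frame. In each initial $2$-rarefaction fan, consider the fronts that survive until time $1$ and end in $J$. Let $Y_i(t)\le Y_i'(t)$ be the extreme ones in the $i$-th fan. Let $S_i(t)$ be the signed sum of the $2$-fronts strictly between them.

No $2$-front crosses $Y_i$ or $Y_i'$, and these two fronts can absorb only shocks. So $S_i(t)\ge S_i(0)-\G_i$, where $\G_i$ is the amount generated between them. By \eqref{adapted},
\[
\dot Y_i'-\dot Y_i\ge S_i(0)-\G_i-C_M\kappa\sum_{Y_i<y_j\le Y_i'}|\sigma_j| .
\]
The intervals $(Y_i,Y_i']$ are disjoint, and they lie in an interval of length $|J|+C_M\kappa$. The small displacements in the scheme do not shorten them. Sum over $i$, integrate in time and use \eqref{localTV}:
\[
\sum_iS_i(0)\le|J|+\G+C_M\kappa(|J|+\kappa)\le2|J|+C_M\kappa^2 .
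\]
The extreme fronts contribute at most $2\nu$ per fan to the initial strength, and this vanishes as $\nu\to0$. Now \eqref{book}, together with the same argument for $1$-fronts, gives \eqref{olei}. The speeds of the shocks played no role.

\emph{Step 3: the weight.} Define
\[
\phi_2(t,y)=\sum_{\substack{2\text{-fronts}\\y_j<y}}|\sigma_j|e^{-|y-y_j|/\ell},\qquad
\phi_1(t,y)=\sum_{\substack{1\text{-fronts}\\y_j>y}}|\sigma_j|e^{-|y-y_j|/\ell}.
\]
Let $\phi_0$ be the part of $\phi_1+\phi_2$ that comes from shocks. If $\kappa$ is small in terms of $M$ and $\ell$, then \eqref{localTV} gives
\begin{equation}\label{phibd}
0\le\phi_i\le CM\ell,\qquad |\partial_t\phi_i|+|\partial_y\phi_i|\le CM\quad\text{between the fronts}.
\end{equation}
At the point $(t,y)$ we use the entropy
\[
\eta^{t,y}=\eta+a_*(\bar w-w_\psi+\eps\phi_2)\,\zeta_2+a_*(z_\psi-\bar z+\eps\phi_1)\,\zeta_1+\phi_0\,\zeta_0 .
\]
For fixed $M$ and $\eps$, it is as close to $\eta$ as we wish when $\ell$ and $\kappa$ are small.

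Across a $2$-shock of strength $-\alpha$, this entropy jumps by $\alpha((1+\eps)a_*\zeta_2+\zeta_0)+O(\alpha^3)\zeta_1$. Hence $g\le0$, by Lemma \ref{small} and Remark \ref{variable}. Across a $2$-rarefaction of strength $\sigma$, it jumps by $-\sigma(1-\eps)a_*\zeta_2$. The bracket in \eqref{rar} vanishes to second order at $u=V_r$, and it is $C^2$-close to minus the function in Lemma \ref{aux}(2). So it is nonpositive, and $g\le C\sigma^2$. The $1$-fronts are symmetric. Altogether, the fronts contribute at most $C_M\nu$ per unit time.

\emph{Step 4: the energy estimate.} Let $I(t)=\{|y|<L_1(2-t)\}$ and
\[
E(t)=\int_{I(t)}\rho\,\eta^{t,y}(u|\psi)\,dy,\qquad E^*=\sup_{0\le t\le1}E(t).
\]
Choose $L_1$ so large that the lateral fluxes have the good sign and $I(1)$ contains the image of $(-1,1)$. Choose $L$ so that the image of $(-L,L)$ contains $I(0)$ and so that $J_i\subset(-L,L)$. Choose $R_0$ so that the whole construction takes place in $Q_{R_0/4}$. These constants are independent of $M$. So are the constants that compare $E$ with the squared $L^2$ distance.

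Let $B(t)=|\{y\in I(t):|u-\bar u|>\delta\}|$. Since $|\psi-\bar u|<\delta/4$, we have $\zeta_0(u|\psi)=\zeta_0(u)\ge0$. By \eqref{phibd} and Lemma \ref{aux}(1), between interactions
\[
\dot E\le CM\eps E+C_MB+C_M\nu .
\]
At an interaction, $\phi_0$ increases by at most the generated amount. The functions $\phi_1,\phi_2$ change by at most the generated amount plus the cancelled size, and the total cancelled size is at most $CM$. So all interactions together multiply $E$ by at most $\exp(CM\eps+C_M\kappa^2)$. The displacements add at most $C_M\nu$. Fix $\eps$ so that $M\eps$ is a small constant. For small $\kappa$ we get
\begin{equation}\label{gronwall}
E^*\le2E(0)+C_M\int_0^1B\,dt+C_M\nu .
\end{equation}

\emph{Step 5: large values of $u-\bar u$.} Let $h_0=\sup_t|\{y\in I(t):|u-\bar u|>\delta/2\}|$. By the definition of $E$ and by \eqref{cacc},
\[
h_0\le C_M\min(E^*,\theta).
\]
Within distance $2h_0$ of any point of $I(t)$, there is a set of measure at least $h_0$ on which $|u-\bar u|\le\delta/2$. Lemma \ref{frac} and \eqref{cacc} therefore give
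\[
\delta^mh_0\int_0^1B\,dt\le Ch_0^2(\theta+h_0),\qquad\text{so}\qquad\int_0^1B\,dt\le C_M\theta E^* .
\]
For small $\theta$, this term is absorbed in \eqref{gronwall}. Thus $E^*\le4E(0)+C_M\nu$, and \eqref{stab} follows in the limit. \qed

\section{Proof of Proposition \ref{mainprop}}\label{final}

\subsection{Near a constant}
The next lemma contains Proposition \ref{mainprop} for constant $\bar u$.

\begin{lemma}\label{const}
There exist $M_0$ and $R_1$ such that, for every $\kappa>0$, there is $\theta>0$ with the following property. If $u$ is an entropy solution with $\iint_{Q_{R_1}}|u-\bar u|^2\le\theta$ for a constant $\bar u\in\V$, then
\[
P(u(t);J)\le M_0|J|+\kappa\qquad\text{for }|t|\le1,\ J\subset(-1,1).
\]
\end{lemma}

\begin{proof}
We fix $M_0$ and then $N\ge2$ below. Put $M=NM_0$. We may assume that $\kappa$ is small. Let $\theta_1$ be small enough for Proposition \ref{step}. For $t_*\in(-3,-2)$ and $r\in(1,4)$, set
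\[
r_n=rN^{-n},\qquad t_n=t_*+r_n,\qquad s_n=t_n-t_{n+1}\in[r_n/2,r_n].
\]
Let $I_n=\{|x|<1+(L+3)\sum_{j<n}r_j\}$. These intervals are bounded independently of $N$, and we take $R_1$ large in terms of this bound and $R_0$. Let $\mathcal A_n$ be the set of functions $\psi=(w_\psi,z_\psi)$ on $I_n$ such that
\[
P(\psi;J)\le M_0|J|/r_n+\kappa/2\qquad\text{for all }J,
\]
and put $e_n=\inf_{\psi\in\mathcal A_n}\int_{I_n}|u(t_n)-\psi|^2$.

\emph{Step 1: choice of $t_*$.} By \eqref{cacc} and the maximal inequality, the times $t_*$ such that
\begin{equation}\label{maximal}
\mu\big(Q_{R_1/2}\cap\{|t-t_*|<s\}\big)\le C\theta s\qquad\text{for all }s>0
\end{equation}
form a set of measure at least $\frac12$. Let $t_*$ be such a time and let $\theta$ be small. We claim that for each $n$ and each $x\in I_{n+1}$, the rescaled solution $u_{(t_{n+1},x),s_n}$ is within $\theta_1$ of some constant in squared $L^2(Q_{R_0})$ distance.

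Suppose that the claim fails along a sequence with $\theta\to0$. If the scales $s_n$ stay bounded below, this contradicts the hypothesis of the lemma. If they tend to $0$, then by \eqref{maximal} the rescaled solutions subconverge to a solution in $\R^2$ with $\mu=0$. This limit is constant by Lemma \ref{frac}, which is again a contradiction.

\emph{Step 2: from one scale to the next.} We show that
\begin{equation}\label{rec}
e_n\le C_1e_{n+1},\qquad\text{with }C_1\text{ independent of }N .
\end{equation}
Let $\psi\in\mathcal A_{n+1}$. Cover $I_n$ by intervals of radius $s_n$ centered at the points $x_j=js_n$. Rescale around $(t_{n+1},x_j)$, and let $\bar u_j$ be the constant from Step 1. In the rescaled variables, $P(\psi;J)\le M|J|+\kappa/2$.

Suppose first that $\int_{-L-1}^{L+1}|u(0)-\psi|^2\le\theta_1$. By \eqref{cacc}, $\int_{-L-1}^{L+1}|\psi-\bar u_j|^2\le C\theta_1$. Compare each value of $\psi$ with its averages over short intervals on the left and on the right, using the bound on $P$. For small $\theta_1$, this gives $|\psi-\bar u_j|\le\kappa$ on $(-L,L)$. In this case let $\psi^j$ be the function given by Proposition \ref{step}.

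Otherwise let $\psi^j=\bar u_j$; then $\int_{-1}^1|u(1)-\psi^j|^2\le C\theta_1$ by \eqref{cacc}. In both cases, $\psi^j$ satisfies \eqref{olei}, and
\[
\int_{-1}^1|u(1)-\psi^j|^2\le C\int_{-L-1}^{L+1}|u(0)-\psi|^2 .
\]

Undo the scaling and glue the $\psi^j$, in the coordinates $(w,z)$, by a partition of unity with slopes $O(1/s_n)$. The result $\psi'$ satisfies
\[
P(\psi';J)\le C|J|/s_n+C_M\kappa^2(1+|J|/s_n).
\]
So $\psi'\in\mathcal A_n$ if $M_0$ is a large constant, independent of $N$, and $\kappa$ is small. The enlarged intervals have bounded overlap, and \eqref{rec} follows.

\emph{Step 3: conclusion.} For large $M_0$, the moving average of $u(t_n)$ over intervals of length $r_n$ belongs to $\mathcal A_n$. Lemma \ref{frac} and H\"older's inequality give
\[
\int_{-3}^{-2}e_n\,dt_*\le CN^{-2n/m}.
\]
Fix $N$ with $N^{2/m}\ge2C_1$. Then $C_1^ne_n\to0$ for almost every $(t_*,r)$. Choose $t_*$ satisfying \eqref{maximal} for which this holds for almost every $r$. By \eqref{rec}, $e_0=0$, so $u(t_*+r)\in\mathcal A_0$. Continuity in time extends the bound to all $|t|\le1$.
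\end{proof}

Near a shock, we also need to know that the incoming waves are small.

\begin{lemma}\label{incoming}
Let entropy solutions $u_n$ converge in $L^2_{\loc}$ to a constant $\bar u$ in a half-plane $\Omega=\{\pm(x-s_0t)>0\}$. Then the convergence is locally uniform. For each bounded interval $J$ with $\{0\}\times\overline J\subset\Omega$,
\[
\limsup_nP(u_n(0);J)\le C|J|/\operatorname{dist}(\{0\}\times J,\partial\Omega).
\]
If the backward $i$-characteristics of $\bar u$ move away from $\partial\Omega$, then $P_i(u_n(0);J)\to0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{const} on squares whose size is a fixed fraction of their distance $D$ from $\partial\Omega$. This gives $P(u_n(t);J)\le C|J|/D+o(1)$, locally uniformly. Together with \eqref{cacc}, it proves the first two assertions.

We can now apply Proposition \ref{step} on such a square, with $M$ fixed, $\kappa$ arbitrarily small, and $\psi_0$ a time slice of $u_n$. By \eqref{stab}, $\psi_1$ is the later time slice of $u_n$. So, for a small time step $s$ and $|J|<s$, \eqref{transp} gives
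\[
\limsup_nP_i(u_n(t);J)\le\limsup_nP_i(u_n(t-s);J')
\]
for every open interval $J'$ containing $\overline J-s\lambda_i(\bar u)$. Divide the given interval into short pieces and iterate backward in time. Each piece reaches an arbitrarily large distance $D$ from $\partial\Omega$ with almost the same length. There its bound is $C|J|/D$, which tends to $0$ as $D\to\infty$.
\end{proof}

\subsection{Near a shock}
By reflection, assume that $\bar u$ is a $1$-shock $(\bar u_l,\bar u_r)$ with speed $s_0$. Write $\bar u_0=\bar u(0,\cdot)$. We work in Lagrangian coordinates. For a function with its large jump at $0$, let $P^{\rm in}$ be $P$ on the left plus $P_1$ on the right, and let $P^{\rm out}$ be $P_2$ on the right.

\emph{Step 1: times at which $u$ is close to the shock at all scales.} Let $\vartheta\in[0,1]$, and let $\E,\E'$ be entropy pairs whose $C^2$ norms are at most a small constant. Consider the couples
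\begin{align*}
\E_l&=\big(\eta(\cdot|\bar u_l),q(\cdot;\bar u_l)\big)+\vartheta\big(\E-\E(\bar u_l)\big),\\
\E_r&=a_0\big(\eta(\cdot|\bar u_r),q(\cdot;\bar u_r)\big)+\vartheta\big(\E'-\E'(\bar u_r)\big)-(0,C\vartheta^2).
\end{align*}
By Lemma \ref{large} and Young's inequality, Lemma \ref{shift} applies to this family. Start the curve $h$ on the line $x=s_0t$, at a time in $(-4,-3)$ where $\int_{-R}^R|u-\bar u|^2\,dx\le\theta$.

Let $\mathfrak m=-D_h\ge0$ be the measure for $\vartheta=0$. Let $u^l$ equal $u$ on the left of $h$ and $\bar u_l$ on its right, and define $u^r$ symmetrically. Then
\begin{equation}\label{margin}
\vartheta\dive\big(\E(u^l)+\E'(u^r)\big)\le\mathfrak m+C\vartheta^2\,dt|_h .
\end{equation}
Integrate $D_h$, for $\vartheta=0$, over a large fixed cone of information that ends at time $0$. This shows that the mass of $\mathfrak m$ in the cone is at most $C\theta$. It also shows that $u(t)$ stays within $C\theta$ of $\bar u_0(\cdot-h(t))$ in squared $L^2$ distance. In particular, $h(t)\to s_0t$ uniformly as $\theta\to0$.

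Restrict $\mathfrak m$ to the cone. Call $t\in(-2,-1)$ \emph{good} if $\mathfrak m(\{|t'-t|<r\})\le\sqrt\theta\,r$ for all $r>0$. The times that are not good have measure at most $C\sqrt\theta$.

Consider a sequence of solutions with $\theta\to0$ and $R\to\infty$. Rescale each one around a point $(t,h(t))$ with $t$ good, by any factor $r\le1$. We claim that the rescaled solutions converge to $\bar u$, and the rescaled curves to $s_0t$. This is clear if $r$ stays bounded below. If $r\to0$, pass to a limit $U$ in $\R^2$, with a limit curve. Then \eqref{margin} holds with $\mathfrak m=0$. Divide by $\vartheta$, let $\vartheta\to0$, and use both signs of $\E$ and $\E'$. We find that $U^l$ and $U^r$ conserve all entropies. By Lemma \ref{frac} they are the constants $\bar u_l$ and $\bar u_r$. The Rankine--Hugoniot relation then identifies the curve, which proves the claim.

By the Lax inequalities, Lemma \ref{incoming} applies to all three incoming families. Fix $\Gamma\ge1$ and $\kappa>0$, and put $f_t=u(t,h(t)+\cdot)$. If $\theta$ is small and $R$ is large, the claim gives, for all good $t$ and all $r\le1$,
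\begin{equation}\label{annulus}
|f_t-\bar u_0|\le\kappa^2,\qquad P^{\rm in}(f_t)\le\kappa^2,\qquad P(f_t)\le C_\Gamma\qquad\text{on }\{r/\Gamma<|x|<\Gamma r\}.
\end{equation}
Fix $c_1>0$ with $|\lambda_i(\bar u_{l})-s_0|\ge10c_1$ and $|\lambda_i(\bar u_{r})-s_0|\ge10c_1$ for $i=1,2$. The claim also gives $|h(t+s)-h(t)-s_0s|\le c_1s$ for good $t$ and $0<s\le1$.

\emph{Step 2: a contraction.} Let $\mathcal A(r)$ be the set of functions $\psi$ on $(-r,r)$ such that
\[
|\psi-\bar u_0|\le\kappa,\qquad P^{\rm in}(\psi)\le\kappa,\qquad P^{\rm out}(\psi)\le K\kappa .
\]
Put $e(t,r)=\inf_{\psi\in\mathcal A(r)}\int_{-r}^r|f_t-\psi|^2$. We show that there are constants $K$ and $C_2$, independent of $\Gamma$, such that
\begin{equation}\label{contr}
e(t+s,c_1s)\le C_2\,e(t,r)\qquad\text{if $t$ and $t+s$ are good and }\ s/\Gamma\le r\le c_1s .
\end{equation}
Here $\Gamma$ is large and $\kappa$ is small in terms of $\Gamma$.

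Rescale so that $s=1$ and $(t,h(t))$ is the origin. Take data equal to an element of $\mathcal A(r)$ on $(-r,r)$, equal to $f_t$ on $r<|x|<L'$, and constant beyond. The fixed length $L'\le\Gamma$ is large enough for the cone of information. By \eqref{annulus}, Lemma \ref{wellposed} applies with $M$ depending on $\Gamma$. Moreover $W^{\rm in}\le C\kappa$, with $C$ independent of $K$ and $\Gamma$.

Run the scheme with the shifts from Lemmas \ref{crude} and \ref{large}. Let $x_*(t)$ be the large front. Let $\phi(t,x)$ be the total size of the small $2$-shocks to the left of $x$ and the small $1$-shocks to the right of $x$. Use the weight
\[
a=\big(\ind_{\{x<x_*\}}+a_0\ind_{\{x>x_*\}}\big)e^{\Lambda\phi}.
\]
Shocks contribute nonpositively to the derivative of $\int a\,\eta(u|\psi)$. By \eqref{rar}, rarefactions contribute at most $C_\Gamma\nu$. At interactions, $\phi$ increases by at most the generated or reflected amount, which is $O(\kappa)$ in total.

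The weight may be large far away, because of the outgoing shocks. However, the initial error is supported in $(-r,r)$, where $\phi\le CK\kappa$ and so $a\le2$. Also $a\ge a_0$ everywhere. Hence the squared $L^2$ error at time $1$ is at most $C_2$ times the initial one, with $C_2$ independent of $\Gamma$.

Consider the interval $|x-s_0|\le2c_1$ at time $1$. By the choice of $c_1$, it contains no original rarefaction front that started in $[-r,r]$, and no original outgoing one. By \eqref{book} and \eqref{annulus}, the incoming rarefactions in this interval have total strength at most $C_\Gamma\kappa^2\le\kappa$. The outgoing ones have total strength at most $C\kappa+C_\Gamma\kappa^2\le K\kappa$, and this fixes $K$.

It remains to adjust $\psi(1)$. Move its large jump to the curve $h$, by extending the appropriate adjacent state across the interval between them. Then truncate $w_\psi$ and $z_\psi$ to within $\kappa$ of their background values. Neither operation increases the positive variations. Neither increases the error, because $|f_{t+s}-\bar u_0|\le\kappa^2$ on the whole interval, by \eqref{annulus} at all scales. Centered at $h$, the result lies in $\mathcal A(c_1)$. This proves \eqref{contr}.

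\emph{Step 3: conclusion.} Fix $N\ge\max(4,2C_2)$ and $\Gamma\ge\max(L',8N/c_1)$. Then fix $\kappa$, and finally $\theta$ and $R$. By the maximal inequality, there is $t_*\in(-2,-\frac74)$ such that good times fill at least nine tenths of $[t_*,t_*+r]$ for every $r\le\frac12$. Choose good times
\[
t_n\in t_*+N^{-n}\big[\tfrac14,\tfrac12\big],\qquad\text{and put }s_n=t_n-t_{n+1}.
\]
Iterating \eqref{contr} gives
\[
e(t_0,c_1s_0)\le C_2^n\,e(t_n,c_1s_n)\le C\,C_2^nN^{-n}\to0 .
\]
So $f_{t_0}\in\mathcal A(c_1s_0)$, where $s_0=t_0-t_1\ge\frac18$ now denotes the first time step. Together with \eqref{annulus}, this shows that $f_{t_0}$ itself satisfies the hypotheses of Lemma \ref{wellposed} on $(-L',L')$.

Run the scheme from this slice up to time $1$; we may assume that $L'$ was chosen large enough for the cone of information to contain $Q_1$. The initial error is zero. By the weighted estimate of Step 2, $u(t)$ is the limit of the approximations on $(-1,1)$ for every $|t|<1$. Their total variation is bounded by a constant that depends only on $\Gamma$ and the shock. This proves Proposition \ref{mainprop}. \qed

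\appendix

\section{Proof of Lemma \ref{frac}}\label{appA}
We use a two-point interaction identity, as Golse \& Perthame \cite{GP} did for scalar laws. Work in the frame $b=1$, and write the pairs $\E_\xi$ in this frame. Then $\Theta_\xi>0$ and $\Xi_\xi=\lambda_2\Theta_\xi$ on $\{w=\xi\}$. For a large integer $n$, define the matrix
\[
\mathsf T^w(u,u')=\iint_{w'<\xi'<\xi<w}(\xi-\xi')^n\,\E_\xi(u)\otimes\E_{\xi'}(u')\,d\xi\,d\xi',
\]
with indices $0,1$. By \eqref{kin}, its columns are entropy pairs in $u$ and its rows are entropy pairs in $u'$, with bounded $C^2$ norms.

Put $D=(w-w')^+$. The weight $(\xi-\xi')^n$ has total mass $D^{n+2}/((n+1)(n+2))$. The corresponding mean of $(w-\xi)+(\xi'-w')$ is $2D/(n+3)$. Hence
\[
\mathsf T^w_{10}-\mathsf T^w_{01}=\frac{D^{n+2}}{(n+1)(n+2)}\Big[\Theta_w(u)\Theta_{w'}(u')\big(\lambda_2(u)-\lambda_2(u')\big)+O(D/n)\Big].
\]
By \eqref{diag}, there is $\eps>0$ such that the bracket is at least $|u-u'|/C$ whenever $D\ge(1-\eps)|u-u'|$ and $n$ is large. For smaller $D$, the bracket is $O(|u-u'|)$ and $D^{n+2}\le(1-\eps)^n|u-u'|^{n+2}$.

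Define $\mathsf T^z$ in the same way, and let
\[
\mathsf T(u,u')=(\mathsf T^w+\mathsf T^z)(u,u')-(\mathsf T^w+\mathsf T^z)(u',u)^{\top}.
\]
One of these four terms has $D=|u-u'|$. Fix $n$ large and set $m=n+3$. Then
\begin{equation}\label{coercive}
\mathsf T_{10}-\mathsf T_{01}\ge C^{-1}|u-u'|^m,\qquad |\mathsf T|\le C|u-u'|^{m-1}.
\end{equation}

Let $\chi\ge0$ be a cutoff supported in a small square inside the image of $Q_{3/2}$. For small $h$, set
\[
\Phi(h)=\iint\chi^m\,(\mathsf T_{10}-\mathsf T_{01})\big(u(t,y),u(t,y+h)\big)\,dy\,dt .
\]
This function is continuous, and $\Phi(0)=0$. Apply \eqref{dom} to the first column in the variables $(t,y)$ and to the first row in the variables $(t',y')$. Use the test function $\chi^m(t,y)\,\omega(y'-y)\,\omega_\eps(t'-t)$, where $\omega_\eps$ is a mollifier. Add the two relations and let $\eps\to0$. The terms involving $\mu$ are bounded by $C\mu(Q_2)\int|\omega|$. With \eqref{coercive} and H\"older's inequality, we obtain
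\[
|\Phi'(h)|\le C\iint\chi^{m-1}|u(t,y)-u(t,y+h)|^{m-1}+C\mu(Q_2)\le C\Phi(h)^{1-1/m}+C\mu(Q_2).
\]
Integration and Young's inequality give $\Phi(h)\le C(|h|\mu(Q_2)+|h|^m)$. Now integrate in $h$, sum over finitely many cutoffs, and return to the variable $x$ by the bilipschitz change of coordinates. This proves the estimate for small $h$, and for the other $h$ it is trivial.

The estimate gives a uniform modulus of continuity in $x$ in $L^2_{\loc}$. By the equation, spatial mollifications of $u$ are Lipschitz in time. Compactness follows.

Finally, let $u$ be a solution in $\R^2$ with $\mu=0$. Apply the estimate to $u_{0,R}$ with $h/R$ in place of $h$. The integral over $Q_R$ is then at most $Ch^{m+1}R^{2-m}$, which tends to $0$ as $R\to\infty$. So $u$ is independent of $x$, and by the equation it is constant. \qed

\section{Proof of Proposition \ref{planar}}\label{appB}
The argument combines the blow-up method of De Lellis, Otto \& Westdickenberg \cite{DOW}, Preiss's translation lemma \cite{Preiss}, and a non-crossing property in the spirit of Marconi \cite{Marconi}. Step 3 is a half-plane Liouville statement, close to that of \cite{Tal2}. We work in the frame $b=1$.

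\begin{lemma}\label{sep}
Let $U$ be an entropy solution in $\R^2$, and let $\Omega$ be the plane or an open half-plane. Suppose that, for each entropy pair $\E$, the measure $\dive(\ind_\Omega\E(U))$ is either nonnegative or nonpositive. Suppose also that $U$ is not constant in $\Omega$.

Then there are closed sets $F^\pm$, each meeting $\Omega$, and a nonempty open cone $\mathcal C$ such that
\[
Y-X\notin\mathcal C\qquad\text{for all }X\in F^+,\ Y\in F^- .
\]
Moreover, near any point of $\overline\Omega\setminus(F^+\cap F^-)$, the sum of the essential oscillations of $w$ and $z$ in $\Omega$ is strictly smaller than in all of $\Omega$.
\end{lemma}

\begin{proof}
By symmetry, assume that $w$ oscillates at least as much as $z$ in $\Omega$. Let $w_-<w_+$ be its essential bounds. Let $\E^\pm$ be the pairs \eqref{kin} with
\[
G=(\xi-w_++\eps)_+^3\qquad\text{and}\qquad G=(w_-+\eps-\xi)_+^3,
\]
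and with $\xi_0=\frac12(w_-+w_+)$. Put $B^\pm=\ind_\Omega\E^\pm(U)$ and $F^\pm=\supp B^\pm$.

For small $\eps$, the field $B^+$ is nonzero in $\Omega$ exactly where $w>w_+-\eps$, and $B^-$ exactly where $w<w_-+\eps$. This proves the last assertion. Each field has slope $\lambda_2(U)+O(\eps)$. By \eqref{diag}, the slopes of $B^+$ and $B^-$ lie in disjoint compact intervals.

Change the signs of $B^\pm$, if necessary, so that $\dive B^\pm\ge0$. They take values in closed convex cones $\mathcal C^\pm$, and $\mathcal C^+$ meets $\pm\mathcal C^-$ only at $0$. Let $\mathcal C$ be the open sector between $\mathcal C^+$ and $-\mathcal C^-$.

Suppose that $X\in F^+$, $Y\in F^-$ and $Y-X\in\mathcal C$. After an affine change of the variables $(t,y)$, we have $X=(0,0)$, $Y=(0,1)$, and $B^\pm=(\varrho^\pm,j^\pm)$ with
\[
0\le\varrho^\pm\le\pm j^\pm\le C'\varrho^\pm
\]
for some $C'$. Multiply $B^\pm$ by $\chi(\pm y-t)$, where $\chi$ is smooth and nondecreasing, zero below $-3$ and one above $-2$. The divergences remain nonnegative. The function
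\[
\mathcal I(t)=\iint_{y<y'}\varrho^+(t,y)\varrho^-(t,y')\,dy\,dy'
\]
is finite and vanishes for $t\ge3$. For mollified fields, its derivative is at least $\int(\varrho^+j^--j^+\varrho^-)\,dy$. This tends to $0$ in $L^1_{\loc}$ as the mollification is removed, because $|B^+||B^-|=0$ almost everywhere. So $\mathcal I$ is nondecreasing, and therefore zero.

On the other hand, $\varrho^+$ has positive mass near $X$, and $\varrho^-$ has positive mass near $Y$. These masses persist forward in time and move at bounded speed, since the divergences are nonnegative. So $\mathcal I>0$ for small positive times, a contradiction.
\end{proof}

\emph{Step 1: typical points.} At a point where $\mu(Q_r(X))=o(r)$, all blow-ups are constant by Lemma \ref{frac}. A $\mu$-null set of points of positive upper $1$-density is $\mathcal H^1$-null. So it suffices to find a planar blow-up at $\mu$-almost every point $X$.

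Let $\mathcal T$ be the set of blow-ups at $X$. It is compact and invariant under dilations. Write $\mu_U$ for the dissipation measure of $U\in\mathcal T$. By \eqref{dom}, each entropy production of $u$ has a bounded density with respect to $\mu$. Take $X$ to be a Lebesgue point of these densities for a countable dense set of entropies. Then every entropy production of every $U\in\mathcal T$ is a constant multiple of $\mu_U$.

Extend $u$ by a constant outside its domain, and fix a countable base $\{\mathcal O_j\}$ of the topology of $L^2_{\loc}$. The sets
\[
A_{j,n}=\{X:\ u_{X,r}\notin\mathcal O_j\text{ for all }r<1/n\}
\]
are closed. Take $X$ to be also a $\mu$-density point of each $A_{j,n}$ that contains it. We claim that
\begin{equation}\label{preiss}
U\in\mathcal T,\quad Y\in\supp\mu_U\qquad\Longrightarrow\qquad U(Y+\cdot)\in\mathcal T .
\end{equation}
Otherwise $U(Y+\cdot)\in\mathcal O_j$ and $X\in A_{j,n}$ for some $j,n$. Let $u_{X,r_i}\to U$. For each $\eps>0$, the measure of $Q_{\eps r_i}(X+r_iY)$ is eventually bounded below by a positive multiple of $r_i$. The complement of $A_{j,n}$ has measure $o(r_i)$ in this square. So there are $X_i\in A_{j,n}$ with $(X_i-X)/r_i\to Y$. Then $u_{X_i,r_i}\to U(Y+\cdot)\in\mathcal O_j$, which contradicts $X_i\in A_{j,n}$. By \eqref{preiss}, the blow-ups of $U$ at points of $\supp\mu_U$ also belong to $\mathcal T$.

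\emph{Step 2: the dissipation lies on a line.} Assume that $\mathcal T$ contains no constant. Choose $U\in\mathcal T$ that minimizes the sum of the oscillations of $w$ and $z$, which is lower semicontinuous. Then $\mu_U\ne0$ by Lemma \ref{frac}. Apply Lemma \ref{sep} in the plane. By minimality and \eqref{preiss}, $\supp\mu_U\subset F^+\cap F^-$. Differences of points of $\supp\mu_U$ therefore avoid $\mathcal C\cup-\mathcal C$, so this set lies on a Lipschitz graph.

On the graph, $\mu_U\le C\mathcal H^1$. Choose a point at which the graph has a tangent line $\mathcal L$ and $\mu_U$ has positive density. We can require it to be a Lebesgue point of both weak normal traces, for a countable dense set of entropies. Blow up at this point, and let $\Omega^\pm$ be the two sides of $\mathcal L$. We obtain an element $U'\in\mathcal T$ for which each $\dive(\ind_{\Omega^\pm}\E(U'))$ is a constant multiple of $\mathcal H^1|_{\mathcal L}$, and $\supp\mu_{U'}=\mathcal L$.

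\emph{Step 3: the two sides are constant.} The elements of $\mathcal T$ with these same one-sided divergences form a compact set. It is invariant under dilations and under translations along $\mathcal L$. In this set, minimize the sum of the oscillations of $w$ and $z$ in $\Omega^+$ and in $\Omega^-$.

Suppose that the minimizer is not constant in one of the half-planes, say $\Omega$. Apply Lemma \ref{sep} there. By minimality, $\mathcal L\subset F^+\cap F^-$. Take $X'\in F^+\cap\Omega$ and $Y'\in F^-\cap\Omega$. The set $(\mathcal L-X')\cup(Y'-\mathcal L)$ contains a vector in every direction not parallel to $\mathcal L$. So it meets $\mathcal C$, a contradiction. The minimizer is thus constant on each side of $\mathcal L$. Since it is an entropy solution, it is planar.

\emph{Step 4: continuity in time.} Fix $t_0$. The solution is weakly continuous in time, and $\eta(u(t))$ has weak one-sided limits $\eta^\pm$ at $t_0$. For almost every $x_0$, the following three facts hold: $(t_0,x_0)$ has a planar blow-up; $x_0$ is a Lebesgue point of $u(t_0)$ and of $\eta^\pm$; and the restriction of $\mu$ to $\{t\ne t_0\}$ has zero $1$-density at $(t_0,x_0)$.

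The planar blow-up has the constant trace $u(t_0,x_0)$ on $\{t=0\}$, so it is that constant. Its entropy has the one-sided traces $\eta^\pm(x_0)$. Hence $\eta^\pm=\eta(u(t_0))$ almost everywhere, and strict convexity of $\eta$ gives strong continuity at $t_0$. \qed

\end{document}
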